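\documentclass[a4paper,11pt,leqno]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\W{\mathbb{W}}
\def\E{\mathbb{E}}
\def\cB{\mathcal{B}}
\def\cD{\mathcal{D}}
\def\cK{\mathcal{K}}
\def\cU{\mathcal{U}}
\def\cZ{\mathcal{Z}}
\def\sG{{\sf G}}
\def\div{{\rm div}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{df}[thm]{Definition}
\newcommand{\pf}{\noindent{\it Proof}\ \ }
\newcommand{\qed}{\hfill\hbox{\rule[-2pt]{3pt}{6pt}}\medskip}

\begin{document}

\title{\bf Classification of chordal and radial multiple SLEs\\
by stochastic log-gases with pair annihilation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The commutation relations of Dub\'edat reduce the definition of a multiple
Schramm--Loewner evolution (SLE) to the choice of a positive solution of the
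Belavin--Polyakov--Zamolodchikov (BPZ) equations. We determine all positive
solutions of the chordal and the radial equations, for every number of curves,
every $\kappa\in(0,8]$ and every value of the radial spectral parameter. No
covariance or growth condition is assumed. The solutions form a simplicial cone,
whose extreme rays are labelled by link patterns and, in the radial case, by a
rate of spiralling. We deduce that the driving process of every multiple SLE
undergoes a finite number of pair annihilations, after which the surviving
particles follow the Dyson model. In particular, the Dyson model, with a constant
drift in the radial case, is the only conformally invariant choice without
collisions.

\medskip
\noindent{\it Keywords:} Multiple SLE, Commutation relations, BPZ equations,
Stochastic log-gases, Dyson model, Dunkl operators
\end{abstract}

\section{Introduction}

This paper takes up a question emphasized by Katori and Koshida \cite{KK21a}:
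which processes should be allowed to drive a multiple SLE? They showed that a
local coupling with a Gaussian free field (GFF) singles out one process on $\R$,
the Dyson model. The principles of commutation \cite{Dub07} and of
reparameterization invariance \cite{Gra07} admit many more. These principles
turn the question into that of finding the positive solutions of a system of
partial differential equations. We find all of these solutions in the chordal and
the radial geometry, in the whole range of $\kappa$ in which the Dyson model is
non-colliding.

Throughout the paper,
\[
0<\kappa\le 8,\qquad k=\frac4\kappa\ge\frac12,\qquad
h=\frac{6-\kappa}{2\kappa}=\frac{3k}{4}-\frac12 .
\]
We treat the two geometries together by setting
\begin{align*}
\mbox{chordal:}\quad & s(x)=x, &&
\W_N=\{x\in\R^N: x_1<\dots<x_N\},\\
\mbox{radial:}\quad & s(x)=2\sin(x/2), &&
\W_N=\{x\in\R^N: x_1<\dots<x_N<x_1+2\pi\},
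\end{align*}
and $u=s'/s$, $\Delta(x)=\prod_{i<j}s(x_j-x_i)$. The multiple Loewner equation is
\[
\frac{dg_t(z)}{dt}=\sum_{i=1}^N 2u(g_t(z)-X_i(t)),\qquad g_0(z)=z,
\]
where in the radial case $e^{\sqrt{-1}z}$ is the coordinate in the unit disc.

Suppose that an SLE($\kappa$) with a smooth drift $b_i(x)$ is grown from each
point $x_i$. Dub\'edat \cite{Dub07} showed that, if these evolutions commute,
then $b_i=\kappa\,\partial_i\log Z$ for a positive function $Z$ such that
$\cD_iZ/Z$ depends only on $x_i$. Here
\[
\cD_i=\frac\kappa2\partial_i^2+\sum_{j\ne i}
\Big(2u(x_j-x_i)\partial_j+2h\,u'(x_j-x_i)\Big).
\]
See also \cite{Gra07}, and \cite{KWW24} for the radial case. If the drifts are
invariant under a common shift of the points, then the functions $\cD_iZ/Z$ are
constants, and (\ref{eq:comm}) below shows that they are equal. In the chordal
case, scale invariance makes the constant zero. This leads to the
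{\it BPZ equations}
\begin{equation}\label{eq:BPZ}
\cD_iZ=0\ \ \mbox{(chordal)},\qquad
\cD_iZ=\frac{\lambda+1}{2\kappa}Z\ \ \mbox{(radial)},\qquad 1\le i\le N,
\end{equation}
with a parameter $\lambda\in\R$. Let $\cZ_N$ be the space of all real solutions
on $\W_N$, and put $\cZ_0=\R$. Solutions are smooth, since the sum of the
equations is elliptic.

\begin{df}
A partition function is a positive element $Z$ of $\cZ_N$. The associated
multiple SLE is the Loewner chain driven by
\begin{equation}\label{eq:SDE}
dX_i=\sqrt\kappa\,dB_i+\kappa\,\partial_i\log Z(X)\,dt
+\sum_{j\ne i}2u(X_i-X_j)\,dt,\qquad 1\le i\le N,
\end{equation}
where the $B_i$ are independent standard Brownian motions.
\end{df}

This is the formulation of Bauer, Bernard and Kyt\"ol\"a \cite{BBK05}, with no
covariance imposed on $Z$. The choice $Z=\Delta^{2/\kappa}$ gives the Dyson model
with $\beta=8/\kappa$, on the line or on the circle.

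Call an ordered pair of distinct labels $(a,b)$ {\it adjacent} if $b$ immediately
follows $a$. In the radial case the order is cyclic. A {\it link pattern}
$\alpha$ on $\{1,\dots,N\}$ is a set of pairs, called {\it links}, that can be
produced by repeatedly deleting a pair which is adjacent among the remaining
labels. The $n(\alpha)=N-2|\alpha|$ labels that are not deleted are called
{\it rays}. For $N=2$ the radial links $(1,2)$ and $(2,1)$ are different, since a
chord can pass on either side of the centre. A pattern is recovered from the
first entries of its links by matching parentheses, so the number of patterns
with $m\le N/2$ links is
\begin{equation}\label{eq:count}
\binom Nm-\binom N{m-1}\ \ \mbox{(chordal)},\qquad
\binom Nm\ \ \mbox{(radial)}.
\end{equation}

For $n\ge1$ we define the set $\sG_n\subset\cZ_n$ of {\it ground solutions} by
\begin{align*}
\mbox{chordal:}\quad&\sG_n=\{\Delta^{2/\kappa}\},\\
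\mbox{radial:}\quad&\sG_n=\big\{\Delta^{2/\kappa}
e^{a(x_1+\dots+x_n)/\kappa}:\ a\in\R,\ a^2=\lambda+n^2\big\}.
\end{align*}
We put $\sG_0=\{1\}$ if $\kappa<8$ in the chordal case and if $\lambda>-4$ in the
radial case. Otherwise $\sG_0=\emptyset$. Our main result is the following.

\begin{thm}\label{thm:main}
Let $\kappa\in(0,8]$ and $N\ge1$, and in the radial case let $\lambda\in\R$. For
each link pattern $\alpha$ and each $E\in\sG_{n(\alpha)}$ there is a partition
function $Z_{\alpha,E}$, and these functions are linearly independent. A solution
$Z$ of {\rm(\ref{eq:BPZ})} is non-negative if and only if
\begin{equation}\label{eq:cone}
Z=\sum_{\alpha}\sum_{E\in\sG_{n(\alpha)}}c_{\alpha,E}\,Z_{\alpha,E}
\qquad\mbox{with all }c_{\alpha,E}\ge0 .
\end{equation}
\end{thm}

Thus for $\kappa<8$ there are exactly $\binom N{\lfloor N/2\rfloor}$ extremal
chordal multiple SLEs. In the radial case there are $2^N$ for $\lambda>-1$. Their
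number drops at the thresholds $\lambda=-n^2$, where $1\le n\le N$ and
$n\equiv N$ mod $2$, and there are none for $\lambda<-N^2$.

The labels have a probabilistic meaning. For an adjacent pair $\ell=(a,b)$, let
$y$ be the gap from $x_a$ to $x_b$. It equals $x_b-x_a$, except that
$y=x_1+2\pi-x_N$ for $\ell=(N,1)$. We will show that
\begin{equation}\label{eq:Lambda}
\Lambda_\ell Z:=\lim_{y\downarrow0}\,y^{2k}(\partial_a-\partial_b)
\big(y^{-k/2}Z\big)
\end{equation}
exists and is an element of $\cZ_{N-2}$ in the remaining variables.

\begin{thm}\label{thm:process}
Let $Z$ be a partition function, written as in {\rm(\ref{eq:cone})}, and start
{\rm(\ref{eq:SDE})} from $x\in\W_N$. Almost surely, if the lifetime is finite,
then it ends with the collision of exactly one adjacent pair $\ell$, and
$\Lambda_\ell Z>0$. Remove this pair, continue with the partition function
$\Lambda_\ell Z$, and repeat. The resulting process is the mixture of the
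processes associated with the $Z_{\alpha,E}$, with weights
\[
c_{\alpha,E}\,Z_{\alpha,E}(x)/Z(x).
\]
For $Z=Z_{\alpha,E}$, the set of annihilated pairs is almost surely $\alpha$.
After the last annihilation the $n(\alpha)$ surviving particles follow the Dyson
model, to which the constant drift $a$ of $E$ is added in the radial case.
\end{thm}

Call a multiple SLE {\it conformally invariant} if its drifts $b_i$ are invariant
under common shifts and, in the chordal case, homogeneous of degree $-1$.

\begin{cor}\label{cor:list}
Let $n=N-2m$ with $0\le m\le N/2$.
\begin{enumerate}
\item[{\rm(i)}] The conformally invariant chordal multiple SLEs form one simplex
for each $n$, with $\binom Nm-\binom N{m-1}$ vertices. The value $n=0$ is omitted
if $\kappa=8$.
\item[{\rm(ii)}] The conformally invariant radial multiple SLEs form one simplex
for each $n\ge1$ and $a\in\R$, and, for $n=0$, one simplex for each $\lambda>-4$.
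Each has $\binom Nm$ vertices.
\item[{\rm(iii)}] A conformally invariant multiple SLE has almost surely no
collision if and only if it is driven by the Dyson model, with a constant drift
in the radial case.
\end{enumerate}
\end{cor}

The process selected by the GFF in \cite{KK21a} is the chordal case $n=N$.

We now describe the closest earlier work. The best understood part of the problem
concerns M\"obius covariant chordal solutions, which for even $N$ and $\kappa<8$
correspond to $n=0$. The picture of pure link patterns and their mixtures was
proposed in \cite{BBK05}. Flores and Kleban \cite{FK15} computed the dimension of
this space under a power-law bound. They introduced the iterated collision limits
on which (\ref{eq:Lambda}) is modelled, and used a maximum principle to prove
uniqueness. The pure partition functions were constructed for irrational $\kappa$
in \cite{KP16}. Their positivity was proved for $\kappa\le4$ in \cite{PW19}, for
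$\kappa\le6$ in \cite{Wu20}, and for $\kappa<8$ in \cite{AHSY23,FLPW24}; see also
\cite{Zha24}. Solutions with rays were constructed by Coulomb gas methods in
\cite{Pel20,Zhang25}.

In the radial case, the relation to the Dyson model is due to Cardy \cite{Car03};
see also \cite{DC07}. The multiple SLEs with $n=N$ were studied in
\cite{HL21,HPW25}, and positive solutions with $n=0$ were constructed in
\cite{FW24}. Krusell, Wang and Wu \cite{KWW24} obtained the classification for
two curves. To our knowledge, the cone of positive solutions had not been
determined for general $N$. Our proof uses none of the constructions just listed,
so it also gives a new proof that the pure partition functions are positive.

The idea is to regard $F=Z/\Delta^{2/\kappa}$ as an eigenfunction of the Dyson
generator with sources on the collision hyperplanes. The individual BPZ equations
imply that the current $\Delta^{8/\kappa}\nabla F$ is bounded up to the whole
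boundary of $\W_N$. Multiple collisions therefore carry no source, and the
sources at pair collisions are the functions $\Lambda_\ell Z$. Positivity can
then be passed between $N$ and $N-2$ particles in both directions. Two algebraic
tools are borrowed from the theory of special functions. The first-order system
of Section~\ref{sec:first} follows the passage from Calogero--Moser to
Knizhnik--Zamolodchikov equations due to Matsuo \cite{Mat92} and Cherednik. The
count $\dim\cZ_N=2^N$ is a standard Gr\"obner basis argument, used for
Muirhead's system in \cite{HNTT13}, and we do not claim it as new.

Section~\ref{sec:gas} rewrites the BPZ equations in terms of the Dyson model.
Section~\ref{sec:coll} studies solutions near collisions. The functions
$Z_{\alpha,E}$ are constructed in Section~\ref{sec:pure}, and the results stated
above are proved in Section~\ref{sec:class}.

\section{Stochastic Log-Gases and the BPZ Equations}\label{sec:gas}

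\subsection{Dyson models on the line and on the circle}

Write $u_{ij}=u(x_i-x_j)$. Let $c_0=0$ in the chordal case and $c_0=-1/4$ in the
radial case. Then
\begin{equation}\label{eq:uid}
u'+u^2=c_0,\qquad u_{ij}u_{il}+u_{ji}u_{jl}+u_{li}u_{lj}=c_0 .
\end{equation}
We always write $Z=\Delta^{k/2}F$. From (\ref{eq:uid}) we obtain
\[
\cD_iZ=\frac\kappa2\,\Delta^{k/2}
\Big(\cB_i+\frac{c_0k^2(N^2-1)}4\Big)F,\qquad
\cB_i:=\partial_i^2+k\sum_{j\ne i}u_{ij}(\partial_i-\partial_j).
\]
Hence (\ref{eq:BPZ}) is equivalent to
\begin{equation}\label{eq:F}
\cB_iF=\nu_NF,\quad 1\le i\le N,\qquad
\nu_N=\begin{cases}0&\mbox{(chordal)},\\
(\lambda+N^2)/\kappa^2&\mbox{(radial)}.\end{cases}
\end{equation}
Put $w=\Delta^{2k}$ and
\[
L=\sum_i\cB_i=w^{-1}\div(w\nabla\,\cdot\,),
\]
so that $LF=N\nu_NF$. The operator $(\kappa/2)L$ generates the Dyson model
\[
dY_i=\sqrt\kappa\,dB_i+4\sum_{j\ne i}u(Y_i-Y_j)\,dt .
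\]
This process is reversible with respect to $w\,dx$. Since $\kappa\le8$, it stays
in $\W_N$ for all time \cite{CL97,CL01}.

Let $N\ge2$. The boundary of $\W_N$ consists of {\it walls}, one for each
adjacent pair. A boundary point is {\it generic} if it lies on only one wall. We
call a smooth function $\varphi$ on $\R^N$ a {\it test function} if it is
invariant under the reflections in the walls and its support meets
$\overline{\W_N}$ in a compact set. Its normal derivative vanishes on each
hyperplane on which $\Delta$ vanishes, and therefore
\begin{equation}\label{eq:Ltest}
|L\varphi|\le C\big(\|\nabla\varphi\|_\infty+\|\nabla^2\varphi\|_\infty\big).
\end{equation}

Let $r=|x|$, $\bar x=N^{-1}\sum_ix_i$ and $D=N+kN(N-1)$. We separate variables
along a cross-section $\Sigma$:
\begin{equation}\label{eq:sep}
\begin{aligned}
\mbox{chordal:}\quad&\Sigma=\W_N\cap\{r=1\},&
L&=\partial_r^2+\frac{D-1}r\partial_r+\frac1{r^2}L_\Sigma,\\
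\mbox{radial:}\quad&\Sigma=\W_N\cap\{\bar x=0\},&
L&=\frac1N\partial_{\bar x}^2+L_\Sigma .
\end{aligned}
\end{equation}
Here $L_\Sigma=w^{-1}\div_\Sigma(w\nabla_\Sigma\,\cdot\,)$. In both cases
$\overline\Sigma$ is compact and meets the walls orthogonally.

We use the following classical eigenfunctions of $L_\Sigma$ and call them
{\it harmonics}.
\begin{itemize}
\item In the chordal case, every symmetric polynomial is a sum of terms
$r^{2l}Y$, where $Y$ is a symmetric homogeneous polynomial with $LY=0$
\cite{DX14}. If $Y$ has degree $p$, then $L_\Sigma Y=-p(p+D-2)Y$.
\item In the radial case, the symmetrizations of
$\exp(\sqrt{-1}\sum_jp_j(x_j-\bar x))$, $p\in\mathbb Z^N$, span a space with a
basis of real eigenfunctions, $L_\Sigma Y=-\varepsilon_YY$. They are given by
Jack polynomials \cite{For10}. Each eigenvalue has finite multiplicity, and
$\varepsilon_Y>0$ unless $Y$ is constant.
\end{itemize}
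We choose the harmonics orthonormal in $L^2(\Sigma,w)$. Their span is dense in
$C(\overline\Sigma)$ by the Stone--Weierstrass theorem.

\subsection{The number of solutions}

The commutation relation of \cite{Dub07} reads
\begin{equation}\label{eq:comm}
[\cD_i,\cD_j]=4u'(x_i-x_j)\,(\cD_i-\cD_j).
\end{equation}
For $N=2$ it follows at once from the form of $\cB_i$, and the terms contributed
by each further point agree by (\ref{eq:uid}). For $I\subset\{1,\dots,N\}$ write
$\partial_I=\prod_{i\in I}\partial_i$.

\begin{prop}\label{prop:rank}
For any $x^0\in\W_N$, the map $F\mapsto(\partial_IF(x^0))_I$ is a bijection from
the solutions of {\rm(\ref{eq:F})} onto $\R^{2^N}$. The same holds over $\C$ for
complex $\lambda$, and the solution with given data is entire in $\lambda$.
\end{prop}

\pf
Put $Q_i=\cB_i-\nu_N$. Consider the ring of differential operators with smooth
coefficients on $\W_N$, modulo the left ideal generated by the $Q_i$. Since
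$Q_i-\partial_i^2$ has order at most one, this quotient is spanned over the smooth
functions by the $\partial_I$. The coefficients in the reduction are polynomial
in $\nu_N$.

We claim that the $\partial_I$ form a basis. Suppose that
$\sum_If_I\partial_I=\sum_iR_iQ_i$, where the $R_i$ have order at most $d$, and
let $r_i(x,\xi)$ be their symbols of order $d$. The polynomial
$\sum_ir_i\xi_i^2$ contains no square-free monomial, so it vanishes. Since
$\xi_1^2,\dots,\xi_N^2$ is a regular sequence, we have
$r_i=\sum_jr_{ij}\xi_j^2$ with $r_{ij}=-r_{ji}$. Choose operators
$R_{ij}=-R_{ji}$ of order $d-2$ with these symbols. Then
\[
\sum_iR_iQ_i=\sum_i\Big(R_i-\sum_jR_{ij}Q_j\Big)Q_i
+\sum_{i<j}R_{ij}[Q_j,Q_i].
\]
By (\ref{eq:comm}), the right side is a combination of the $Q_i$ with
coefficients of order less than $d$. Iterating gives $f_I=0$ for all $I$.

The commuting operators $\partial_i$ thus act on a free module of rank $2^N$.
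Consequently (\ref{eq:F}) is equivalent to a first-order linear system for
$(\partial_IF)_I$ which satisfies the Frobenius integrability condition. As
$\W_N$ is convex, the assertions follow.
\qed

\section{Solutions near Collisions}\label{sec:coll}

In this section $N\ge2$. Let $\cU=\R^N$ in the chordal case and
$\cU=\{x:|x_i-x_j|<2\pi\mbox{ for all }i,j\}$ in the radial case. The radial
equations and $\Delta$ are invariant under
$x\mapsto(x_2,\dots,x_N,x_1+2\pi)$, and some power of this map sends any given
point of $\overline{\W_N}$ into $\cU$. It therefore suffices to prove local
statements in $\cU$.

\subsection{A first-order system}\label{sec:first}

Let $\sigma_{ij}$ exchange the variables $x_i$ and $x_j$. The Dunkl operators
\[
T_i=\partial_i+k\sum_{j\ne i}\frac{1-\sigma_{ij}}{x_i-x_j}
\]
act on smooth functions on $\cU\setminus\{\Delta=0\}$ and commute with each other
\cite{Dun89}. We use these rational operators in both geometries. Extend a
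solution $F$ of (\ref{eq:F}) to a symmetric function on
$\cU\setminus\{\Delta=0\}$, and put
\[
\Psi_I=\Big(\prod_{i\in I}T_i\Big)F,\qquad \Psi=(\Psi_I)_{I\subset\{1,\dots,N\}}.
\]
Then $\Psi_\emptyset=F$, $\Psi_{\{i\}}=\partial_iF$ and
$\sigma_{ij}\Psi=P_{ij}\Psi$. Here $P_{ij}$ is the permutation matrix that
exchanges $i$ and $j$ in the index $I$. It is symmetric, with eigenvalues $\pm1$.

\begin{lem}\label{lem:KZ}
There are matrices $C_i(x)$, smooth on all of $\cU$ and polynomial in $\nu_N$,
such that
\begin{equation}\label{eq:KZ}
\partial_i\Psi=\Big(k\sum_{j\ne i}\frac{P_{ij}-1}{x_i-x_j}+C_i(x)\Big)\Psi .
\end{equation}
The function $w|\Psi|$ is bounded near each point of $\overline{\W_N}\cap\cU$. On
each bounded subset of $\W_N$, the functions $wF$ and $w\nabla F$ are bounded,
and $wF\to0$ uniformly as the smallest gap tends to zero.
\end{lem}

\pf
The function $v(x)=u(x)-1/x$ is smooth at $0$, and (\ref{eq:F}) can be written as
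\begin{equation}\label{eq:T2}
T_i^2F=\nu_NF-k\sum_{j\ne i}v(x_i-x_j)(T_i-T_j)F .
\end{equation}
If $f$ is smooth on $\cU$, then
\[
T_i(fG)=f\,T_iG+(\partial_if)G
+k\sum_{j\ne i}\frac{f-\sigma_{ij}f}{x_i-x_j}\,\sigma_{ij}G,
\]
and all coefficients on the right are smooth on $\cU$. Apply a monomial in the
$T_j$ to (\ref{eq:T2}). We see that any monomial containing a square, applied to
$F$, is a combination of monomials of lower degree applied to $F$, with
coefficients smooth on $\cU$. By induction on the degree, $T_i\Psi=C_i\Psi$. This
is (\ref{eq:KZ}).

Let $x\in\W_N$ be close to a given point of $\overline{\W_N}\cap\cU$, and put
$x(t)=x+t(1,2,\dots,N)$ for $0\le t\le t_0$, with $t_0$ small. All differences
$x_j(t)-x_i(t)$ with $i<j$ increase. Since $P_{ij}-1\ge-2$, (\ref{eq:KZ}) gives,
for $\Psi\not\equiv0$,
\[
\frac d{dt}\log|\Psi(x(t))|\ge
-2k\frac d{dt}\sum_{i<j}\log(x_j(t)-x_i(t))-C .
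\]
The endpoint $x(t_0)$ stays in a compact subset of $\W_N$. Integration yields
$w(x)|\Psi(x)|\le C$. Finally, if $y$ is the smallest gap of $x$, then
\[
w(x)|F(x)|\le Cw(x)+C\int_0^{t_0}\frac{w(x)}{w(x(t))}\,dt
\le Cw(x)+C\int_0^{t_0}\Big(\frac y{y+t}\Big)^{2k}dt,
\]
which tends to zero with $y$.
\qed

\subsection{Annihilation operators}

\begin{prop}\label{prop:ann}
Let $Z\in\cZ_N$ and let $\ell$ be an adjacent pair.
\begin{enumerate}
\item[{\rm(i)}] The limit {\rm(\ref{eq:Lambda})} exists locally uniformly at
generic points of the wall. It does not depend on the position of the colliding
pair, and it belongs to $\cZ_{N-2}$. In the coordinates of
Proposition~{\rm\ref{prop:rank}}, the map $\Lambda_\ell$ is entire in $\lambda$.
\item[{\rm(ii)}] As $x$ tends to a generic point of the wall,
\begin{equation}\label{eq:asym}
y^{-k/2}Z=\Big(\frac12\Lambda_\ell Z+o(1)\Big)\int_y^1t^{-2k}\,dt .
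\end{equation}
In particular, $Z\ge0$ implies $\Lambda_\ell Z\ge0$.
\item[{\rm(iii)}] If $\ell'$ is an adjacent pair disjoint from $\ell$, then
$\Lambda_\ell\Lambda_{\ell'}Z=\Lambda_{\ell'}\Lambda_\ell Z$.
\end{enumerate}
\end{prop}

\pf
(i) Let $\ell=(j,j+1)$, and use the coordinates $y$, $\xi=(x_j+x_{j+1})/2$ and
$(x_l)_{l\notin\ell}$. Near a generic point of the wall, $\Phi=y^{2k}\Psi$ is
bounded. With $P=P_{j,j+1}$, (\ref{eq:KZ}) gives
\[
\partial_y\Phi=\Big(\frac{k(P+1)}y+B\Big)\Phi ,
\]
where $B$ is smooth across the wall. The equations for the tangential derivatives
of $\Phi$ have smooth coefficients. Put $\Phi^\pm=\frac12(1\pm P)\Phi$. Then
$\partial_y\Phi^-=O(1)$ and $\partial_y(y^{-2k}\Phi^+)=O(y^{-2k})$. Hence
\begin{equation}\label{eq:pm}
\Phi^-\mbox{ is Lipschitz up to the wall},\qquad \Phi^+=O(y\log(1/y)).
\end{equation}
It follows that $\Phi$ converges as $y\downarrow0$, together with its tangential
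derivatives, and that $y\partial_y\Phi\to0$. The estimates are locally uniform in
$\lambda\in\C$, so the limits are entire in $\lambda$.

Let $H=\lim y^{2k}(\partial_j-\partial_{j+1})F$. By (\ref{eq:pm}),
\[
y^{2k}\partial_jF\to\frac H2,\qquad y^{2k}\partial_{j+1}F\to-\frac H2,\qquad
y^{2k}F\to0,\qquad y^{2k}\partial_lF\to0\quad(l\notin\ell).
\]
The function $G=y^{-k/2}Z$ is the product of $F$ and the smooth positive function
$(\Delta/y)^{k/2}$. So the limit (\ref{eq:Lambda}) exists, and
\[
\Lambda_\ell Z=H\,\widehat\Delta^{k/2}\prod_{l\notin\ell}|s(\xi-x_l)|^k,
\]
where $\widehat\Delta$ is $\Delta$ in the remaining variables. The singular terms
cancel in the equation $(\cB_j-\cB_{j+1})F=0$, which reads
\[
\partial_\xi(\partial_j-\partial_{j+1})F+k\sum_{l\notin\ell}
\big(u_{jl}(\partial_j-\partial_l)-u_{j+1,l}(\partial_{j+1}-\partial_l)\big)F=0 .
\]
Multiply by $y^{2k}$ and let $y\downarrow0$. We get
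$\partial_\xi H+k\sum_{l\notin\ell}u(\xi-x_l)H=0$, that is,
$\partial_\xi\Lambda_\ell Z=0$.

Now let $i\notin\ell$, and write the $i$-th BPZ equation in terms of $G$. The
terms of $\cD_i$ that involve $x_j$ and $x_{j+1}$ become
\begin{equation}\label{eq:pairterms}
2u(\xi-x_i)\partial_\xi+2u'(\xi-x_i)\Big(y\partial_y+\frac k2+2h\Big),
\end{equation}
plus $y^2$ times a combination of $\partial_\xi$, $y\partial_y$ and $1$ with
smooth coefficients. Apply $-2y^{2k}\partial_y$ to the equation, and use
\[
y^{2k}\partial_y\,(y\partial_y)=(y\partial_y+1-2k)\,y^{2k}\partial_y .
\]
As $y\downarrow0$, the remainder tends to zero, and (\ref{eq:pairterms})
contributes
\[
2u(\xi-x_i)\,\partial_\xi\Lambda_\ell Z
+2u'(\xi-x_i)\Big(1-\frac{3k}2+2h\Big)\Lambda_\ell Z=0 .
\]
What remains is the $i$-th BPZ equation for $\Lambda_\ell Z$ in $N-2$ variables,
with the same $\lambda$.

(ii) We have $\partial_yG=-(\frac12\Lambda_\ell Z+o(1))y^{-2k}$. Integrate this,
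and note that $\int_0^1t^{-2k}dt=\infty$ because $\kappa\le8$.

(iii) Let $\ell'=(l,l+1)$ have gap $y'$. Work near a point at which only $y$ and
$y'$ vanish, and put $\Phi=(yy')^{2k}\Psi$. Decompose $\Phi$ under the commuting
matrices $P_{j,j+1}$ and $P_{l,l+1}$. The proof of (\ref{eq:pm}) applies to each
gap, uniformly in the other. Thus the component that is odd under both matrices
is Lipschitz, and the other three tend to zero as $(y,y')\to0$. So $\Phi$ has a
joint limit.

By (i), the two sides of (iii) are the two iterated limits of
\[
(yy')^{2k}(\partial_j-\partial_{j+1})(\partial_l-\partial_{l+1})
\big((yy')^{-k/2}Z\big).
\]
This expression is a combination of components of $\Phi$ with smooth
coefficients. Indeed, $\Psi_{\{l\}}$ and $\Psi_{\{l+1\}}$ are fixed by
$\sigma_{j,j+1}$, so no factor $1/y$ occurs when (\ref{eq:KZ}) is used to
differentiate them in $x_j$ or $x_{j+1}$. Hence the iterated limits agree.
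\qed

Two orders of deleting the links of a pattern differ by a sequence of exchanges of
consecutive deletions, where the two pairs exchanged are disjoint and both
adjacent at that stage. By (iii), each pattern $\alpha$ therefore defines an
operator
\[
\Lambda_\alpha:\cZ_N\to\cZ_{n(\alpha)},
\]
which preserves non-negativity. For $\alpha=\emptyset$ it is the identity.

\subsection{Green's formula and a maximum principle}

The outward unit normal to the wall $\ell=(a,b)$ is
$(\partial_a-\partial_b)/\sqrt2$. At generic points, the outward flux of
$w\nabla F$ is therefore
\[
J_\ell=\frac1{\sqrt2}\,(\Delta/y)^{3k/2}\big|_{y=0}\ \Lambda_\ell Z .
\]

\begin{lem}\label{lem:green}
For $Z\in\cZ_N$ and every test function $\varphi$,
\[
\int_{\W_N}F\,(L\varphi-N\nu_N\varphi)\,w\,dx
=-\sum_\ell\int_{{\rm wall}\ \ell}\varphi J_\ell\,dS .
\]
\end{lem}

\pf
Apply the divergence theorem to $w(F\nabla\varphi-\varphi\nabla F)$ on the set
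where all gaps exceed $\delta$. By Lemma~\ref{lem:KZ} and (\ref{eq:Ltest}), this
vector field and its divergence are bounded. Its normal component converges to
$-\varphi J_\ell$ at generic boundary points. Let $\delta\downarrow0$ and use
bounded convergence.
\qed

\begin{lem}\label{lem:max}
Let $Z\in\cZ_N$ and $f=F|_\Sigma$. Suppose that $L_\Sigma f=qf$ for a constant
$q>0$, and that $\Lambda_\ell Z\ge0$ for every adjacent pair $\ell$. Then $f\ge0$.
\end{lem}

\pf
Let $\psi:\R\to[0,1]$ be smooth, non-increasing, and positive exactly on
$(-\infty,0)$. Let $\Sigma_\delta$ be the part of $\Sigma$ where all gaps exceed
$\delta$. The divergence theorem gives
\[
\int_{\Sigma_\delta}\big(\psi'(f)|\nabla_\Sigma f|^2+qf\psi(f)\big)w
=\int_{\partial\Sigma_\delta}\psi(f)\,w\,\partial_{\rm out}f
\ge-\int_{\partial\Sigma_\delta}(w\,\partial_{\rm out}f)_- .
\]
The function $w\,\partial_{\rm out}f$ is bounded and converges to $J_\ell\ge0$ at
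generic boundary points. So the right side tends to zero. The integrand on the
left is non-positive, and it is negative wherever $f<0$. Hence $f\ge0$.
\qed

\section{Partition Functions with a Given Link Pattern}\label{sec:pure}

Define an operator on $\cZ_N$ by
\[
A=\sum_ix_i\partial_i+Nh\ \ \mbox{(chordal)},\qquad
A=\sum_i\partial_i\ \ \mbox{(radial)}.
\]
It generates dilations or common shifts. The limit (\ref{eq:Lambda}) commutes
with shifts, and it raises the degree of homogeneity by $3k/2-1=2h$. Hence
$A\Lambda_\alpha=\Lambda_\alpha A$.

\subsection{Solutions without annihilation}

Let $\cK_N\subset\cZ_N$ be the common kernel of the operators $\Lambda_\ell$,
with $\cK_0=\cZ_0$ and $\cK_1=\cZ_1$. It is finite-dimensional and invariant
under $A$.

\begin{lem}\label{lem:K}
Let $N\ge1$.
\begin{enumerate}
\item[{\rm(i)}] In the chordal case, $\dim\cK_N\le N+1$, and $F$ is a polynomial
for every $Z\in\cK_N$. If $F$ is not constant, then its homogeneous part of
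highest degree takes a negative value on $\W_N$.
\item[{\rm(ii)}] In the radial case with $\nu_N\ge0$, we have $Z\in\cK_N$ if and
only if $F$ is a function of $\bar x$ with $F''=N^2\nu_NF$. In particular
$\dim\cK_N=2$.
\end{enumerate}
\end{lem}

\pf
The case $N=1$ is immediate. Let $N\ge2$ and $Z\in\cK_N$.

(i) For a harmonic $Y$ of degree $p$, put
$F_Y(r)=\int_\Sigma F(r\theta)Y(\theta)w(\theta)\,d\theta$. Apply
Lemma~\ref{lem:green} to $\varphi=\chi(r)Y(\theta)$ with
$\chi\in C_c^\infty(0,\infty)$. By (\ref{eq:sep}),
\[
F_Y''+\frac{D-1}rF_Y'-\frac{p(p+D-2)}{r^2}F_Y=0,
\]
so $F_Y$ is a combination of $r^p$ and $r^{2-D-p}$. Lemma~\ref{lem:KZ} gives
$|F_Y'(r)|\le Cr^{N-D}$ for small $r$, which excludes the second term. Some
non-zero polynomial in $A$ annihilates $Z$, so only finitely many $F_Y$ are
non-zero. Since $wF$ is bounded on each sphere and the harmonics span a dense
subspace of $C(\overline\Sigma)$, the function $F$ is a finite linear combination
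of the polynomials $Y$. Those of positive degree are orthogonal to the constants,
which proves the last assertion.

The vector $\Psi$ is now polynomial, and $\Psi_I(0)$ depends only on $|I|$. To
bound the dimension it suffices to show that $\Psi(0)=0$ implies $\Psi=0$.
Otherwise, let $\Psi^{(p)}$ be the lowest non-zero homogeneous part of $\Psi$,
with $p\ge1$. Multiplying (\ref{eq:KZ}) by $x_i$ and summing gives
$p\Psi^{(p)}=k\sum_{i<j}(P_{ij}-1)\Psi^{(p)}$. This is impossible, since
$P_{ij}-1\le0$.

(ii) In the same way, the coefficient $F_Y(\bar x)$ of a harmonic $Y$ satisfies
$F_Y''=N(N\nu_N+\varepsilon_Y)F_Y$, and only finitely many coefficients are
non-zero. Hence
\[
F=F_0(\bar x)+\sum_be^{bN\bar x}f_b,\qquad F_0''=N^2\nu_NF_0 .
\]
The sum is finite, each $b$ is real with $b^2>\nu_N$, and each $f_b$ is a
combination of non-constant harmonics. Each term is a spectral component of $F$
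for $\sum_i\partial_i$, so it solves (\ref{eq:F}). For $f=f_b$ this means
\[
\cB_if+2b\,\partial_if=(\nu_N-b^2)f .
\]
Multiply by $w\,\partial_if$ and sum over $i$. Since $\sum_i\partial_if=0$ and
$\sum_{i\ne j}u_{ij}\,\partial_if\,\partial_jf=0$, we obtain
\[
\frac12\sum_i\partial_i\big(w(\partial_if)^2\big)+2b\,w|\nabla f|^2=0 .
\]
The vector field in the first term is shift invariant and vanishes on the walls.
Integration over $\Sigma$ therefore gives $\nabla f=0$, so that $f_b=0$. The
converse is clear.
\qed

Call $n\ge0$ {\it admissible} if $\sG_n\ne\emptyset$. If $n$ is admissible, so is
$n+2$. A ground solution $E\in\sG_n$ belongs to $\cK_n$ and satisfies
$AE=\gamma_EE$. Here $\gamma_E=0$ for $n=0$, and in general
\[
\gamma_E=h_n:=\frac{kn(n+2)}4-\frac n2\ \ \mbox{(chordal)},\qquad
\gamma_E=\frac{na}\kappa\ \ \mbox{(radial)}.
\]
Let $n$ be admissible and $n'\in\{n+2,n+4,\dots\}$. By Lemma~\ref{lem:K}, the
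eigenvalues $\gamma'$ of $A$ on $\cK_{n'}$ lie in $h_{n'}+\{0,1,2,\dots\}$ in the
chordal case. In the radial case they are $\pm n'\sqrt{\lambda+n'^2}/\kappa$.
Since $h_{n+2}-h_n=k(n+2)-1>0$ for admissible $n$, it follows that
\begin{equation}\label{eq:gap}
\gamma'>\gamma_E\ \ \mbox{(chordal)},\qquad
|\gamma'|>|\gamma_E|\ \ \mbox{(radial)}.
\end{equation}

\subsection{Existence and positivity}

Let $\cZ_N^{(m)}$ be the space of $Z\in\cZ_N$ such that $\Lambda_\alpha Z=0$ for
all patterns with $m+1$ links. These spaces increase from $\cZ_N^{(-1)}=\{0\}$ to
$\cZ_N^{(\lfloor N/2\rfloor)}=\cZ_N$. The map
\begin{equation}\label{eq:graded}
\cZ_N^{(m)}\to\bigoplus_{|\alpha|=m}\cK_{N-2m},\qquad
Z\mapsto(\Lambda_\alpha Z)_{|\alpha|=m},
\end{equation}
commutes with $A$ and has kernel $\cZ_N^{(m-1)}$.

\begin{lem}\label{lem:onto}
If $N-2m$ is admissible, then the map {\rm(\ref{eq:graded})} is onto.
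\end{lem}

\pf
Put $e_0=1$. For $n\ge1$ put $e_n=n+1$ in the chordal case and $e_n=2$ in the
radial case. Let $d_m=\sum_{|\alpha|\le m}e_{n(\alpha)}$. By (\ref{eq:count}),
\[
d_{\lfloor N/2\rfloor}=2^N
\]
in both cases. If $N-2m$ is admissible, then $\dim\cK_n\le e_n$ for
$n=N-2m,\dots,N-2,N$ by Lemma~\ref{lem:K}. So it suffices to prove that
$\dim\cZ_N^{(m)}\ge d_m$.

In the chordal case, and in the radial case with $\lambda>0$, the bound
$\dim\cK_n\le e_n$ holds for every $n$. Since $\dim\cZ_N=2^N$, this forces
$\dim\cZ_N^{(m)}=d_m$ for every $m$. For general $\lambda$, the space
$\cZ_N^{(m)}$ is the kernel of a matrix that is entire in $\lambda$, by
Proposition~\ref{prop:ann}. The rank of this matrix is $2^N-d_m$ for all
$\lambda>0$, and hence at most $2^N-d_m$ for all $\lambda$.
\qed

\begin{prop}\label{prop:pure}
Let $\alpha$ be a pattern with $m$ links, and let $E\in\sG_{n(\alpha)}$. There is
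a unique $Z_{\alpha,E}\in\cZ_N^{(m)}$ such that
\[
AZ_{\alpha,E}=\gamma_EZ_{\alpha,E},\qquad
\Lambda_{\alpha'}Z_{\alpha,E}=\delta_{\alpha\alpha'}E
\quad\mbox{whenever }|\alpha'|=m .
\]
For every pattern $\alpha'$,
\begin{equation}\label{eq:rec}
\Lambda_{\alpha'}Z_{\alpha,E}=
\begin{cases}Z_{\alpha\setminus\alpha',E}&\mbox{if }\alpha'\subset\alpha,\\
0&\mbox{otherwise}.\end{cases}
\end{equation}
The function $Z_{\alpha,E}$ is positive. In the chordal case it is invariant under
common shifts.
\end{prop}

\pf
By Lemma~\ref{lem:onto}, some $Z\in\cZ_N^{(m)}$ has the required values
$\Lambda_{\alpha'}Z$. Then $(A-\gamma_E)Z\in\cZ_N^{(m-1)}$. By
(\ref{eq:graded}) and (\ref{eq:gap}), the operator $A-\gamma_E$ is invertible on
$\cZ_N^{(m-1)}$. So exactly one correction of $Z$ by an element of this space is
an eigenfunction. This proves existence and uniqueness.

Let $\ell$ be adjacent. If $\ell\in\alpha$, then $\Lambda_\ell Z_{\alpha,E}$ has
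the properties that characterize $Z_{\alpha\setminus\{\ell\},E}$. If
$\ell\notin\alpha$, it has these properties with all data equal to zero, so it
vanishes. Iteration gives (\ref{eq:rec}).

We prove positivity by induction on $m$. For $m=0$ we have $Z_{\emptyset,E}=E$.
Let $m\ge1$, $n=n(\alpha)$ and $Z=Z_{\alpha,E}$. By (\ref{eq:rec}) and the
induction hypothesis, $\Lambda_\ell Z\ge0$ for every $\ell$.

In the chordal case, $F$ is homogeneous of degree $d=h_n-h_N<0$. By
(\ref{eq:sep}), $f=F|_\Sigma$ satisfies $L_\Sigma f=qf$ with $q=-d(d+D-2)$. Since
$h_n\ge-1/8$ and $N\ge2$,
\[
d+D-2=h_n+\frac{3kN(N-2)}4+\frac{3N}2-2>0,
\]
and so $q>0$. In the radial case, $F=e^{\gamma_E\bar x}f$ with $f$ shift
invariant, and $L_\Sigma f=qf$ with $q=N\nu_N-\gamma_E^2/N$. This is positive by
(\ref{eq:gap}).

In both cases Lemma~\ref{lem:max} gives $Z\ge0$. As $Z\not\equiv0$, the strong
maximum principle gives $Z>0$.

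Finally, in the chordal case $E$ is shift invariant, so
$\sum_i\partial_iZ\in\cZ_N^{(m-1)}$. This function is annihilated by
$A-\gamma_E+1$, and hence vanishes by (\ref{eq:gap}).
\qed

\noindent{\bf Example 4.1}\ \
Take $\kappa=4$ and $N=2$ in the radial case, and put $y=x_2-x_1$. For
$\lambda=-16b^2$ with $0<b<1/2$, the two functions without rays are positive
multiples of
\[
\frac{\sin(b(2\pi-y))}{\sqrt{\sin(y/2)}}\qquad\mbox{and}\qquad
\frac{\sin(by)}{\sqrt{\sin(y/2)}} .
\]
At $b=1/2$, that is at $\lambda=-4$, both expressions become multiples of the
ground solution with two rays. For $b>1/2$ they change sign.

\section{Classification of Multiple SLEs}\label{sec:class}

\subsection{The cone of partition functions}

\begin{lem}\label{lem:adm}
If $Z\in\cZ_N$ is non-negative and $n(\alpha)$ is not admissible, then
$\Lambda_\alpha Z=0$.
\end{lem}

\pf
The operators $\Lambda_\alpha$ preserve non-negativity, so it suffices to prove
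two statements about a non-negative $Z\in\cZ_N$:
\begin{enumerate}
\item[(a)] in the radial case with $N\ge1$ and $\nu_N<0$, we have $Z=0$;
\item[(b)] if $N=2$ and $\sG_0=\emptyset$, then $\Lambda_\ell Z=0$ for every
$\ell$.
\end{enumerate}

Consider the radial case with $\nu_N\le0$. Let $M(t)\ge0$ be the integral of $wF$
over $\{\bar x=t\}$, with $M=F$ if $N=1$. Apply Lemma~\ref{lem:green} to functions
of $\bar x$. In the sense of distributions we get $M''=N^2\nu_NM-J$, where
$J(t)\ge0$ is a positive constant times the total flux through the walls at
$\bar x=t$. Thus $M$ is concave and non-negative on $\R$, and hence constant. It
follows that $J=0$ and $\nu_NM=0$. This proves (a) and the radial case of (b).

In the chordal case of (b) we have $\kappa=8$, and $\log(x_2-x_1)$ solves
(\ref{eq:F}) with non-zero flux. Hence $F=c\log(x_2-x_1)+F_0$, where $F_0$ is a
polynomial as in Lemma~\ref{lem:K}(i). Letting $|x|\to\infty$ shows that $F_0$ is
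constant. Then $F\ge0$ forces $c=0$.
\qed

\noindent{\it Proof of Theorem \ref{thm:main}}\ \
The functions $Z_{\alpha,E}$ are positive by Proposition~\ref{prop:pure}. To see
that they are independent, take a linear relation and apply $\Lambda_\alpha$,
where $\alpha$ has the largest number of links among the patterns that occur. By
(\ref{eq:rec}) we obtain a relation among the elements of $\sG_{n(\alpha)}$, and
these are independent.

Let $Z\ge0$. We show by downward induction on $m$ that there are coefficients
$c_{\alpha',E}\ge0$, for $|\alpha'|>m$, such that
\[
Z':=Z-\sum_{|\alpha'|>m}\sum_Ec_{\alpha',E}Z_{\alpha',E}\in\cZ_N^{(m)} .
\]
The case $m=-1$ is the theorem. By Lemma~\ref{lem:adm}, the statement holds with
an empty sum for the largest $m$ such that $N-2m$ is admissible. If there is no
such $m$, the same lemma gives $Z=0$.

Assume the statement for some $m\ge0$. Let $|\alpha|=m$, $n=N-2m$ and
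$K_\alpha=\Lambda_\alpha Z'\in\cK_n$. By (\ref{eq:rec}),
\begin{equation}\label{eq:dominate}
0\le\Lambda_\alpha Z=K_\alpha+\sum_{\alpha'\supsetneq\alpha}\sum_E
c_{\alpha',E}Z_{\alpha'\setminus\alpha,E}.
\end{equation}
We claim that $K_\alpha$ is a non-negative combination of the elements of
$\sG_n$. For $n=0$ the sum in (\ref{eq:dominate}) is empty and the claim is
clear. Let $n\ge1$.

In the chordal case, divide (\ref{eq:dominate}) by $\Delta^{k/2}$. The first term
becomes a polynomial, and the other terms become homogeneous of negative degree.
Dilating $x$ to infinity shows that the highest homogeneous part of the
polynomial is non-negative. By Lemma~\ref{lem:K}(i), the polynomial is a
non-negative constant.

In the radial case with $\nu_n>0$, the set $\sG_n=\{E_+,E_-\}$ is a basis of
$\cK_n$, and we write $K_\alpha=c_+E_++c_-E_-$. Shift all points by $t$ and let
$t\to\pm\infty$. By (\ref{eq:gap}), each of $E_+$ and $E_-$ dominates all other
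terms of (\ref{eq:dominate}) in one of these two limits. Hence $c_\pm\ge0$.

In the radial case with $\nu_n=0$, none of $n-2,n-4,\dots$ is admissible, so the
sum in (\ref{eq:dominate}) is empty. Then $K_\alpha/\Delta^{k/2}$ is a
non-negative affine function of $\bar x\in\R$, and hence a constant.

This proves the claim. Write $K_\alpha=\sum_Ec_{\alpha,E}E$ with
$c_{\alpha,E}\ge0$. Then
\[
Z'-\sum_{|\alpha|=m}\sum_Ec_{\alpha,E}Z_{\alpha,E}\in\cZ_N^{(m-1)},
\]
which completes the induction.
\qed

\subsection{Driving processes}

Let $\zeta$ be the lifetime of (\ref{eq:SDE}) in $\W_N$. The generator of $X$ is
\[
\frac\kappa2L+\kappa\nabla\log F\cdot\nabla .
\]
By Girsanov's theorem, the law of $X$ up to time $t$ on the event $\{t<\zeta\}$
is the law of the Dyson model $Y$ weighted by
\begin{equation}\label{eq:girs}
e^{-\kappa N\nu_Nt/2}\,F(Y(t))/F(x).
\end{equation}

\begin{lem}\label{lem:life}
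Let $Z=Z_{\alpha,E}$ with $\alpha\ne\emptyset$. From any starting point, almost
surely $\zeta<\infty$, and $X(t)$ converges as $t\uparrow\zeta$ to a generic point
of a wall $\ell\in\alpha$.
\end{lem}

\pf
The probabilities of the events in question are harmonic functions of the
starting point for an elliptic operator, and hence continuous. So it suffices to
start $X$ from one finite measure with a positive density. Put
\[
\rho_t(x)=\begin{cases}
(1+t)^{-D/2}\exp\big(-|x|^2/(2\kappa(1+t))\big)&\mbox{(chordal)},\\
(1+t)^{-1/2}\exp\big(-N\bar x^2/(2\kappa(1+t))\big)&\mbox{(radial)}.
\end{cases}
\]
This is a bounded solution of $\partial_t\rho=(\kappa/2)L\rho$. By reversibility,
the Dyson model carries $\rho_0w\,dx$ to $\rho_tw\,dx$. We start $X$ from the
finite measure $F\rho_0w\,dx$ and write $\E$ for the corresponding integral. By
(\ref{eq:girs}) and $\nu_N\ge0$, the density of $X(t)$ on $\{t<\zeta\}$ is
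\begin{equation}\label{eq:dens}
e^{-\kappa N\nu_Nt/2}F\rho_tw\le Fw .
\end{equation}

Let $d<0$ and $q>0$ be as in the proof of Proposition~\ref{prop:pure}. The total
mass of (\ref{eq:dens}) is proportional to $(1+t)^{d/2}$ in the chordal case and
to $e^{-\kappa qt/2}$ in the radial case. Hence $\zeta<\infty$. Moreover $X$ is
bounded on $[0,\zeta)$. Indeed, $|X|^2/\kappa$ solves a squared Bessel equation in
the chordal case, and $\bar X$ is a Brownian motion with constant drift in the
radial case.

Let $\varphi$ be a test function and $T>0$. By (\ref{eq:dens}), the expected
total variation of the drift of $\varphi(X)$ up to time $T\wedge\zeta$ is at most
\begin{equation}\label{eq:var}
\kappa T\int_{\W_N}\big(F|L\varphi|+|\nabla F||\nabla\varphi|\big)w\,dx .
\end{equation}
This is finite by Lemma~\ref{lem:KZ}, and the martingale part has bounded
quadratic variation. So $\varphi(X(t))$ converges as $t\uparrow\zeta$. Test
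functions separate the points of $\overline{\W_N}$, and hence $X(t)$ converges to
a boundary point $X(\zeta)$.

Let $\Gamma$ be a compact set of non-generic boundary points. It lies in finitely
many affine subspaces of codimension two. Mollify the indicator of the
$2\delta$-neighbourhood of the orbit of $\Gamma$ under the reflection group. This
gives a test function $\varphi_\delta$ with values in $[0,1]$, equal to one on
$\Gamma$, such that
\[
|\nabla\varphi_\delta|\le C\delta^{-1},\qquad
|L\varphi_\delta|\le C\delta^{-2}.
\]
Its support in $\W_N$ lies within $3\delta$ of $\Gamma$ and has volume
$O(\delta^2)$. On this support, $w|\nabla F|$ is bounded and $wF\to0$ uniformly,
by Lemma~\ref{lem:KZ}. So (\ref{eq:var}) tends to zero for
$\varphi=\varphi_\delta$, and so does $\E[\varphi_\delta(X(0))]$. It follows that
$\E[\varphi_\delta(X(T\wedge\zeta))]\to0$. Since $T$ and $\Gamma$ are arbitrary,
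$X(\zeta)$ is almost surely generic.

Finally, let $\ell\notin\alpha$ be adjacent. Since $N-2$ is admissible, we can
take $E'\in\sG_{N-2}$ and $Z'=Z_{\{\ell\},E'}$. The process $(Z'/Z)(X(t))$ is a
positive local martingale on $[0,\zeta)$, so it is almost surely bounded. We have
$\Lambda_\ell Z=0$ and $\Lambda_\ell Z'>0$. By (\ref{eq:asym}), $Z'/Z$ tends to
infinity at each generic point of the wall $\ell$. Hence $X(\zeta)$ does not lie
on this wall.
\qed

\noindent{\it Proof of Theorem \ref{thm:process}}\ \
For $Z=Z_{\alpha,E}$, apply Lemma~\ref{lem:life} and (\ref{eq:rec}) repeatedly.
The links of $\alpha$ are annihilated one at a time, and the last partition
function is $E$. For $Z=E$, the equation (\ref{eq:SDE}) is the Dyson model, with
the additional drift $a$ in the radial case. It has no further collisions.

For general $Z$, choose a label $(\alpha,E)$ with probability
$c_{\alpha,E}Z_{\alpha,E}(x)/Z(x)$, and run the process of $Z_{\alpha,E}$. By
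(\ref{eq:girs}), the resulting process has the law of (\ref{eq:SDE}) up to time
$\zeta$. Given its path up to a time $t<\zeta$, the label has the conditional
probability $(c_{\alpha,E}Z_{\alpha,E}/Z)(X(t))$.

If $\zeta<\infty$, then exactly one pair $\ell$ collides, and it belongs to the
chosen pattern. Hence $\Lambda_\ell Z>0$. By (\ref{eq:asym}) and martingale
convergence, the conditional probability of the label given the path up to
$\zeta$ is
\[
c_{\alpha,E}\,\Lambda_\ell Z_{\alpha,E}/\Lambda_\ell Z,
\]
evaluated at the remaining particles. By (\ref{eq:rec}), these are the weights
that the theorem assigns to the partition function $\Lambda_\ell Z$. By induction
on $N$, the process therefore continues as the process of $\Lambda_\ell Z$.
\qed

\noindent{\it Proof of Corollary \ref{cor:list}}\ \
Every chordal partition function is shift invariant, by Theorem~\ref{thm:main}
and Proposition~\ref{prop:pure}. In both geometries, conformal invariance is thus
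equivalent to $\partial_i(AZ/Z)=0$ for all $i$, that is, to $Z$ being an
eigenfunction of $A$. By (\ref{eq:gap}), different ground solutions $E$ in
(\ref{eq:cone}) have different eigenvalues $\gamma_E$. So $Z$ is an eigenfunction
exactly when a single $E$ occurs. In the radial case with $n\ge1$, the pair
$(n,a)$ determines $\lambda=a^2-n^2$. The drifts determine $Z$ up to a constant
factor, so (i) and (ii) follow from (\ref{eq:count}). By
Theorem~\ref{thm:process}, there is almost surely no collision exactly when only
$\alpha=\emptyset$ occurs. This proves (iii).
\qed

\noindent{\bf Remark 5.1}\ \
Consider the chordal case with $N$ even and $\kappa<8$. By (\ref{eq:graded}) and
(\ref{eq:gap}), the functions $Z_{\alpha,1}$ without rays form a basis of
$\ker A$. The space of M\"obius covariant solutions with a power-law bound is
contained in $\ker A$, and its dimension is the same Catalan number \cite{FK15}.
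So the two spaces coincide. Thus homogeneity of degree $-Nh$ alone implies both
M\"obius covariance and the power-law bound. By (\ref{eq:asym}) and
(\ref{eq:rec}), the $Z_{\alpha,1}$ are positive multiples of the pure partition
functions.

\medskip
\noindent{\bf Remark 5.2}\ \
Our results concern partition functions and driving processes. We have not
studied the continuity of the curves generated by these Loewner chains; for the
chordal Dyson model this is done in \cite{KK21b}. Two classification problems are
left open here. For $\kappa>8$ the integral in (\ref{eq:asym}) converges, and a
positive solution can have negative flux. For the quadrant system of
\cite{KK21a}, which has a second marked boundary point and is driven by the
Bru--Wishart process, the behaviour of solutions at the marked points needs a
separate analysis.

\end{document}
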